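# The singularities of 2+1 dimensional scalar field collapse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study circularly symmetric collapse of a massless scalar field with negative cosmological constant in 2+1 dimensions, assuming neither smallness nor self-similarity. For analytic data, every first singularity on the axis approaches one of Garfinkle's exact solutions, with an integer index $n$, and is a limit of trapped circles. Every index occurs. For smooth data the only other possibility is a singularity that is degenerate to infinite order. We construct one that is locally naked and lies on the threshold of collapse. A locally naked singularity of index $n\ge3$ can have $C^{n-1}$ data, but never $C^n$ data.

## I. Introduction

Since the work of Choptuik [1], the threshold of black hole formation has been associated with self-similar solutions. That a general collapse approaches such a solution is usually known only from simulations. In 2+1 dimensions the candidates are explicit. Garfinkle [2] found a family of self-similar scalar field solutions with $\Lambda=0$, which are smooth at the past light cone of the singularity when a parameter $n$ is a positive integer. The member $n=4$ fits the simulations of Pretorius and Choptuik [3]. Reference [2] neglects $\Lambda$, takes self-similarity as an ansatz, and argues that $n$ need not be an integer.

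The linear perturbations of these solutions were found in reference [4], and corrections in $\Lambda$ were considered in references [5,6]. Jałmużna, Gundlach and Chmaj [7] removed the trapped region of the $n=4$ solution by attaching a different exterior at the light cone. The result is only $C^3$, and they conjectured that it approximates an analytic critical solution.

Recently Cicortas [8] proved a mass gap for this system and showed that generic $C^k$ data form no naked singularities. Cicortas and Rodnianski [9] then constructed, for each $n\ge4$, a locally naked singularity with $\Lambda<0$ on the threshold of collapse. They prescribe Garfinkle's field on the axis and obtain $C^3$ data. They remark that there seems to be no obstruction to higher regularity, and that simulations suggest smooth data for $n=4$.

Here we begin with an arbitrary first singularity and derive its structure. This shows that there is an obstruction for each finite $n$, and it also leads to a threshold solution with $C^\infty$ data. Section II gives the field equations and section III states the results. In section IV we compare a given solution with one that has no ingoing radiation, which determines $n$. Section V proves convergence to the exact solution, section VI constructs the examples, and section VII compares with earlier results.

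## II. Field equations

We write $\Lambda=-\mu<0$ and choose units in which

$$G_{ab}+\Lambda g_{ab}=\nabla_a\phi\nabla_b\phi-\tfrac12 g_{ab}\nabla^c\phi\nabla_c\phi .$$

Our $\phi$ is $\sqrt{4\pi}$ times that of reference [2]. The metric is

$$ds^2=2\Omega\,dx\,dw+r^2d\theta^2 .\tag{1}$$

Here $w$ labels ingoing light rays and increases to the future, while $x$ labels outgoing rays and decreases to the future. Define

$$\nu=r_x,\quad \lambda=r_w,\quad \eta=\sqrt r\,\phi_x,\quad \zeta=\sqrt r\,\phi_w,\quad b=(\ln\Omega)_w,\quad g=\Omega/\nu .$$

The field equations become

$$\lambda_x=\nu_w=\mu\Omega r,\qquad b_x=\mu\Omega-\frac{\zeta\eta}{r},\tag{2}$$

$$\zeta_x=-\frac{\lambda\eta}{2r},\qquad \eta_w=-\frac{\nu\zeta}{2r},\tag{3}$$

$$\lambda_w=b\lambda-\zeta^2,\qquad (\ln g)_x=\frac{\eta^2}{\nu}.\tag{4}$$

With a regular axis $\nu>0$, and a circle is trapped when $\lambda<0$.

Data are given on an outgoing ray that starts on the axis, with $w$ an affine parameter. The function $\phi(w)$ is free, and $r_{ww}=-r\phi_w^2$. We use the standard local theory (see [8]): smooth data have a unique maximal development, which on compact sets depends continuously on the data. Away from the axis, a solution in a characteristic rectangle continues as long as $1/r,\ r,\ \Omega,\ \lambda,\ \nu$ stay bounded. Indeed, equations (3) then bound $\zeta$ and $\eta$, equation (2) bounds the derivatives of $\ln\Omega$, and higher derivatives obey linear equations.

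On the axis $|\nabla r|^2=2\lambda/g$ equals 1. Let $\sigma(w)$ be the common value of $g$ and $2\lambda$ where the ray $w$ meets the axis. Proper time on the axis is $\sigma\,dw$, and along that ray

$$g=\sigma\exp\int_0^r r\phi_r^2\,dr,\qquad \lambda=\frac\sigma2+\mu\int_0^r gr\,dr .\tag{5}$$

So on such a ray $\lambda>0$, and $g$ and $\lambda$ are bounded by their initial values.

Let $w_*$ be the supremum of the $w$ whose rays reach a regular point of the axis, and suppose that the data extend beyond $w_*$. By (5) and $(\ln\nu)_w=\mu gr$, the solution continues across $w=w_*$ away from the axis. The endpoint $\mathcal O$ of the axis is a *first singularity*, and $w=w_*$ is its past light cone. Since $\lambda$ is bounded, $r\to0$ along the cone.

We set $w_*=0$ and choose $x=r$ on the cone. We scale lengths and $w$ so that the initial ray is $x=1$ and $\Omega(1,w)=1$. Let $\eta_0(x)$ and $g_0(x)$ be the values on the cone. Then $g_0'=\eta_0^2g_0$ and $g_0(1)=1$. With the Cauchy–Schwarz inequality this gives

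$$\int_x^1\eta_0^2=-\ln g_0(x),\qquad \int_0^x g_0|\eta_0|\le x^{1/2}g_0(x).\tag{6}$$

We need one further result, the mass gap theorem of Cicortas [8]. It states that for $C^k$ data, $k\ge2$, if $m=1+\mu r^2-|\nabla r|^2$ is less than 1 at a circle on the initial cone, then the solution is regular in the domain of dependence of the part of the cone inside that circle. If $\lambda(x,0)$ had a positive limit as $x\to0$, then $m(x,0)<1$ for small $x$, and $\mathcal O$ would be regular. Hence

$$\lambda(x,0)=\mu\int_0^x x'g_0\,dx' .\tag{7}$$

It follows that $\sigma\to0$ as $w\to0$. By (5), $\phi_r$ is unbounded near $\mathcal O$, and so is the curvature component $R_{ab}\nabla^aw\nabla^bw=(\phi_r/g)^2$.

As in reference [9], we call the singularity *locally naked* if there are no trapped circles and all the rays $x>0$ extend to a common value $w>0$.

## III. Critical solutions

Let $\tau(w)=\int_w^0\sigma$ be the proper time left before $\mathcal O$ when the ray $w$ reaches the axis. Put $V=\tau/2$, and label each outgoing ray by the value $U$ of $V$ at which it leaves the axis. The past of $\mathcal O$ is $0\le V\le U$, and there

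$$ds^2=-4e^{2\omega}dU\,dV+r^2d\theta^2 .$$

In these coordinates the solutions of reference [2] have $r=\rho\equiv U-V$ and

$$\phi_n=-2c\ln\frac{\sqrt U+\sqrt V}{\sqrt2},\qquad e^{2\omega_n}=\left[\frac{(\sqrt U+\sqrt V)^2}{4\sqrt{UV}}\right]^{2c^2},\qquad c^2=1-\frac1{2n}.\tag{8}$$

**Theorem 1.** *At any first singularity of a smooth solution, exactly one of the following holds.*

*(i) There are an integer $n\ge1$, the index, and a constant $\tau_0>0$ such that $\tau=\tau_0|w|^{2n}\,[1+O(|w|^{1/3})]$. For a constant $\phi_0$, one of the two signs of $c$, and $\delta=1/(50n)$,*

$$|\phi-\phi_0-\phi_n|+\Big|\frac r\rho-1\Big|+|\omega-\omega_n|+\Big[\int_V^U\rho\,\big(\partial_U(\phi-\phi_n)\big)^2dU\Big]^{1/2}\le CU^\delta\tag{9}$$

*for $0<V\le U$ and small $U$. Moreover $\mathcal O$ is a limit of trapped circles, and for small $x$ the outgoing ray $x$ ends before $w=Cx^{1/2n}$.*

*(ii) $\tau=O(|w|^N)$ for every $N$.*

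*If $\phi(1,w)$ is real analytic near $w=0$, then (i) holds.*

The estimate (9) is uniform up to the light cone. On the axis it gives $\phi=\phi_0-c\ln\tau+O(\tau^\delta)$.

**Theorem 2.** *Let $\Lambda<0$.*

*(a) For every $n\ge1$ there are real analytic data whose first singularity has index $n$.*

*(b) For every $n\ge3$ there are $C^{n-1}$ data that form a locally naked singularity with $\tau\asymp|w|^{2n}$ and satisfying (9). No $C^2$ solution with $\tau\asymp|w|^{2n}$ and $C^n$ data is locally naked.*

*(c) There are $C^\infty$ data on a finite outgoing ray that form a locally naked singularity. They are a $C^\infty$ limit of data that are regular throughout their domain of dependence, and also a $C^\infty$ limit of data that form trapped circles.*

## IV. Comparison solution

We first build a solution with the same values on the light cone but with no ingoing radiation at $r=0$. It is a version of the "null continuation" of reference [7] and of the exterior solution of reference [9]. What we need in addition is that it exists for arbitrary cone data and is analytic in $w$, so that it can also be used inside the cone. Write $A=\ln(\Omega/g_0)$.

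**Lemma 1.** *There are absolute constants $c_0$ and $C$ with the following property. For any cone data with $g_0'=\eta_0^2g_0$ and $g_0(1)=1$, there is a solution of (2)–(4), marked by a star, on $0<x\le1$, $|w|\le c_0/\mu$. It is holomorphic in complex $w$, takes the given values of $r,\Omega,\phi$ at $w=0$, and has $\Omega^*(1,w)=1$. It satisfies*

$$|A^*|+|r^*/x-1|+|\nu^*-1|+|\eta^*-\eta_0|\le C\mu|w|,\qquad r^*\asymp x,$$

$$|b^*|\le C\mu,\qquad |\lambda^*|\le C\mu x^2g_0,\qquad |\zeta^*|\le C\mu x^{3/2}g_0 .\tag{10}$$

*For real $w$ it is real and $\lambda^*>0$. It depends continuously on $\mu$ and on the cone data, for locally uniform convergence in $0<x\le1$.*

*Proof.* Consider continuous triples $(A,r,\eta)$ that are holomorphic in $|w|<w_0$, with norm $\sup(|A|+|r/x-1|+|\eta-\eta_0|)$. Put $\Omega=g_0e^A$ and define in turn

$$\lambda=\mu\int_0^x\Omega r,\qquad \zeta=-\int_0^x\frac{\lambda\eta}{2r},\qquad b=-\int_x^1\Big(\mu\Omega-\frac{\zeta\eta}r\Big),\qquad \nu=1+\mu\int_0^w\Omega r .$$

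Map the triple to

$$\Big(\int_0^wb,\quad x+\int_0^w\lambda,\quad \eta_0-\int_0^w\frac{\nu\zeta}{2r}\Big).$$

On the ball of radius $1/2$, the monotonicity of $g_0$ and (6) give the bounds (10), first for $\lambda$, then for $\zeta$, then for $b$. So for $\mu w_0\le1$ the image has norm at most $C\mu w_0$. The map is holomorphic in the triple. By Cauchy's estimate it is a contraction of the ball of radius $1/4$ once $\mu w_0$ is less than an absolute constant.

The fixed point solves (2) and (3), with $\phi^*$ obtained by integrating $\zeta^*/\sqrt{r^*}$ in $w$. Those equations imply that $\lambda_w-b\lambda+\zeta^2$ is independent of $x$, and it tends to zero as $x\to0$. They also imply that $\nu_x-\nu(\ln\Omega)_x+\eta^2$ is independent of $w$, and it vanishes at $w=0$. This proves (4).

By (6), the contributions to the integrals from small $x$ are uniformly small. Each iterate therefore depends continuously on the data, and the iteration converges at a uniform rate. ∎

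Now return to the singular solution. By (7), $\lambda=\lambda^*$ on the cone. Define

$$D(w)=\phi_w(1,w)-\phi^*_w(1,w).\tag{11}$$

The function $D$ cannot vanish identically on an interval $(-s,0]$. If it did, the two solutions would have the same data on $x=1$ and on $w=0$, and so would agree for $-s<w\le0$. But $r$ vanishes on the axis, at positive values of $x$, whereas $r^*\asymp x$.

The next lemma shows that $D$ controls the solution near $\mathcal O$. That polynomially small radiation outside the cone produces trapped circles is the instability mechanism of reference [8]. We use the estimate on both sides of the cone.

**Lemma 2.** *Fix $K$ and an integer $N\ge1$, and let $s$ be sufficiently small. Suppose that $|D|\le Ks^{N-1}$ for $|w|\le s$, and define $y$ by $y^2g_0(y)=s^{2N}$. Then the solution exists on $y\le x\le1$, $|w|\le s$, and*

$$\lambda(y,w)=-\int_0^wD^2+O(s^{2N-2/3}).\tag{12}$$

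*For $-s\le w<0$, and for the points with $x\le y$ on the ray $w$,*

$$\sigma(w)=2\int_w^0D^2+O(s^{2N-2/3}),\tag{13}$$

$$\zeta=D(w)+O\big(s^{N-2/3}+\sigma|\ln\sigma|^{1/2}r^{-1/2}\big).\tag{14}$$

*The constants, and the required smallness of $s$, depend only on $K,N,\mu$.*

*Proof.* Put $\alpha=s^{N-1}$ and $L=|\ln s|^{1/2}$. Since $y\le1$ and $g_0\le1$, we have $y\ge s\alpha$ and $g_0(y)\ge s^{2N}$. By (6), the $L^2$ norm of $\eta_0$ on $[y,1]$ is $O(L)$.

Let $\Delta$ denote the difference between a quantity and its starred value, and put $e=|\Delta A|+|\Delta r|/x+|\Delta\nu|$. Starting from $w=0$, where $e=0$ and $\Delta\zeta=D(0)$, assume that for $y\le x\le1$

$$|\Delta\zeta|\le(K+1)\alpha,\qquad e\le s^{3/4}\alpha x^{-1/2}.\tag{15}$$

Then $e\le s^{1/4}$, so $r\asymp x$, $\nu\asymp1$ and $\Omega\asymp g_0$. We improve (15) in four steps.

First, (3) gives $|\Delta\eta_w|\lesssim\alpha/x+x^{1/2}e$. Hence $|\Delta\eta|\lesssim s\alpha/x\le1$, and

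$$\int_y^1\big(|\eta|+|\eta^*|\big)\lesssim L,\qquad \int_x^1\frac{|\eta|}{x'}\,dx'\lesssim Lx^{-1/2}.$$

Second, $\Delta b=0$ at $x=1$, and (2) gives

$$|\Delta b_x|\lesssim e+\alpha|\eta|/x+x^{1/2}\big(|\Delta\eta|+|\eta^*|e\big).$$

So $|\Delta b|\lesssim\alpha Lx^{-1/2}$ and $|\Delta A|\lesssim s\alpha Lx^{-1/2}\le s^{1/2}L$.

Third, (4) gives

$$\Delta\lambda_w=b\,\Delta\lambda+\lambda^*\Delta b-\Delta\zeta\,(\Delta\zeta+2\zeta^*).$$

Since $\Delta\lambda=0$ at $w=0$ and $\int|b|\,dw\lesssim1$, we find

$$|\Delta\lambda|\lesssim s\alpha\,(\alpha+Lx^{3/2}).$$

Integrating in $w$ gives $|\Delta r|/x\lesssim s\alpha$, and (2) gives $|\Delta\nu|\lesssim s\alpha$. Thus $e\lesssim sL\alpha x^{-1/2}$, which improves the second bound in (15).

Fourth, $\Delta\zeta=D+O(s\alpha)$ at $x=1$, and

$$|\Delta\zeta_x|\lesssim|\Delta\lambda|\,|\eta|/x+x|\Delta\eta|+x|\eta^*|e .$$

The integral over $[y,1]$ is at most a constant times $s\alpha^2Ly^{-1/2}+s\alpha L^2+s^{3/4}\alpha L$. Therefore

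$$\Delta\zeta=D+O(\alpha s^{1/3}),$$

which improves the first bound in (15). By continuity the estimates hold for all $|w|\le s$. For $w<0$ the rectangle does not meet the axis, since $r\asymp x$. For $w>0$ the continuation criterion of section II gives existence.

At $x=y$ we have $|\zeta^*|\lesssim(y^2g_0)^{3/4}\le s\alpha$, $A=O(s^{1/3})$ and $\lambda(y,0)=O(s^{2N})$. Integrating $(\lambda e^{-A})_w=-\zeta^2e^{-A}$ gives (12). For $w<0$ and $x\le y$ we have $g\le g(y,w)\lesssim g_0(y)$. So (5) gives $\lambda(y,w)=\sigma/2+O(s^{2N})$, which proves (13).

Finally, along the ray $w$ we have $\zeta_r=-\lambda\phi_r/(2\sqrt r)$ and $\lambda\lesssim\sigma+gr^2$. By (5), the integrals from the axis to $x=y$ satisfy

$$\int r\phi_r^2\,dr\lesssim|\ln\sigma|,\qquad \int gr\phi_r^2\,dr\le g(y,w).$$

The Cauchy–Schwarz inequality then bounds $|\zeta-\zeta(y,w)|$ by a constant times $\sigma|\ln\sigma|^{1/2}r^{-1/2}+y^{3/2}g_0(y)$. This proves (14). ∎

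We can now prove all of Theorem 1 except (9). If $D$ vanishes to infinite order at $w=0$, then (13), with $w=-s$ and $N$ arbitrary, gives case (ii). For analytic data this is impossible, because $D$ is then analytic and does not vanish identically.

Otherwise $D=aw^{n-1}+O(w^n)$ with $a\ne0$. Taking $N=n$ in (13) gives

$$\sigma=\frac{2a^2}{2n-1}|w|^{2n-1}\,[1+O(|w|^{1/3})],\qquad V=\frac{a^2|w|^{2n}}{2n(2n-1)}\,[1+O(|w|^{1/3})].\tag{16}$$

By (12), $\lambda(y,s)<0$ for small $s$, and these trapped circles tend to $\mathcal O$. Also

$$\int_0^s\lambda(y,w)\,dw\le-\kappa s^{2n}$$

for some $\kappa>0$. If a ray $x\le y$ reaches $w=s$, then $\lambda_x>0$ gives $0<r(x,s)\le x-\kappa s^{2n}$. Since $y\ge s^n$, the ray $x=\kappa s^{2n}$ ends before $w=s$, as claimed.

The same argument proves the second statement of Theorem 2(b). The two lemmas need only a $C^2$ solution, and for $C^n$ data $D$ is $C^{n-1}$. If $\tau\asymp|w|^{2n}$, then (13) rules out a nonzero Taylor coefficient of $D$ of order less than $n-1$. It also rules out $D=o(w^{n-1})$. Hence $D=aw^{n-1}+o(w^{n-1})$ with $a\neq0$ on both sides of the cone, and (12) gives trapped circles.

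## V. Approach to self-similarity

It remains to prove (9). Constants may now depend on the solution. Put $\beta=1/(6n)$. From (16), $\sigma\asymp V^{1-1/2n}\gtrsim V$ and

$$\frac{2D}{\sigma}=cV^{-1/2}\,[1+O(V^\beta)],\qquad c^2=1-\frac1{2n}.\tag{17}$$

This is where the value of $c$ in (8) comes from.

On the axis $r_U=-r_V=1$. Equation (5) gives $r_V=-2\lambda/\sigma=-1+O(r^2/V)$. Now integrate $(\ln r_U)_w=\mu gr$ outward from the axis. The range of $w$ is $O(\min(1,\rho/V))$, and $r$ increases along the ray. Thus $r\asymp\rho$ and

$$r_U,\ \frac r\rho=1+O\big(\min(\rho,\rho^2/V)\big).\tag{18}$$

So $p=\ln(r/\rho)$ satisfies $|p_U|+|p_V|\lesssim\rho/V$.

Regard $t=-(U+V)$ and $\rho$ as time and radius in flat 2+1 dimensional spacetime, where $\phi_n$ is a free wave. Then $\chi=\phi-\phi_n$ satisfies

$$(\partial_t^2-\nabla^2)\chi=F\equiv-\tfrac12(p_U\phi_V+p_V\phi_U).\tag{19}$$

Fix a small scale $\epsilon$ and put

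$$V_0=\epsilon^{1.1},\qquad W=\epsilon^{0.95},\qquad Y=\epsilon^{0.9},\qquad L=|\ln\epsilon|^{1/2}.$$

We first work in the region $Q$ given by $V_0\le V\le U\le Y$. There $x\asymp U\le V^{2/3}$, which is much smaller than $|w|^n\asymp V^{1/2}$. So (14) applies with $s=|w|$ and $N=n$. We combine it with (17), (18) and the relations

$$\sqrt r\,\phi_V=-2\zeta/\sigma,\qquad \sqrt\rho\,\partial_V\phi_n=-cV^{-1/2}+O(\rho^{-1/2}).$$

The result is

$$\sqrt\rho\,|\chi_V|\lesssim V^{\beta-1/2}+L\rho^{-1/2}.\tag{20}$$

By (5), $\int\rho\phi_U^2\,dU\lesssim L^2$ on each ingoing ray in $Q$. Hence on each such ray

$$\Big(\int\rho F^2dU\Big)^{1/2}\lesssim L\,(Y/V_0)^{3/2}=L\epsilon^{-0.3}.\tag{21}$$

We call $\int\rho\,\chi_U^2\,dU$ the flux of $\chi$ on an ingoing ray. Let $f(V)=\chi(Y,V)$. Split $f=f_1+f_2$ by applying a smooth cutoff to $f'$, so that $f_1'$ is supported in $V\le2W$, $f_2'$ is supported in $V\ge W$, and $f_1(Y)=0$. Write $\chi=\chi_1+\chi_2+\chi_3$. Here $\chi_1$ and $\chi_2$ are the free waves with data $f_1$ and $f_2$ on $U=Y$, and $\chi_3$ solves (19) with zero data.

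A free wave with values $h$ on the axis, and the Abel inversion that gives $h$ from its data, are

$$\chi_j=\frac1\pi\int_0^\pi h_j\big(U\cos^2\tfrac\vartheta2+V\sin^2\tfrac\vartheta2\big)d\vartheta,\qquad h_j(z)=f_j(Y)-\int_z^Yf_j'(V)\sqrt{\frac{Y-z}{V-z}}\,dV .\tag{22}$$

For $\chi_1$, insert (20) into (22) and into conservation of energy. Both $\sup|\chi_1|$ and the square root of its flux are then

$$O\big(W^\beta+L\sqrt{W/Y}\big).$$

For $\chi_2$, differentiate (22). For $z\le W/2$,

$$h_2'(z)=-\frac1{2\sqrt{Y-z}}\int_W^Y\frac{(Y-V)f_2'(V)}{(V-z)^{3/2}}\,dV=O(L/W),$$

because $(Y-V)|f_2'|\lesssim L\sqrt{Y/V}$ by (20). So in $U\le\epsilon$ the oscillation of $\chi_2$ and the square root of its flux are $O(L\epsilon/W)$.

For $\chi_3$, the energy inequality and (21) bound the square root of the flux by

$$C\int\|F\|_{L^2}\,dt\lesssim YL\epsilon^{-0.3}.$$

For a pointwise bound we use the retarded Green function. The squared interval from $(U,V)$ to an earlier point $(U',V')$ at angle $\vartheta$ is $4(I\cos^2\frac\vartheta2+J\sin^2\frac\vartheta2)$, where

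$$I=(U'-U)(V'-V)\ \ge\ J=(U'-V)(V'-U).$$

The angular integral of its inverse square root, over the set where it is positive, is $O(|J|^{-1/2})$. This is immediate for $J>0$, and follows for $J<0$ by the substitution $\tan\frac\vartheta2$. Since $U'-V\ge\rho'$,

$$|\chi_3|\lesssim\iint_Q\frac{\sqrt{\rho'}\,|F|}{|V'-U|^{1/2}}\,dU'dV'\lesssim YL\epsilon^{-0.3}.$$

All three bounds are $O(\epsilon^\delta)$.

Next consider the thin layer $0\le V\le V_0$, $\epsilon/4\le U\le\epsilon$. Apply (14) with $s$ chosen so that $V(-s)=V_0$. Since $s^nL\epsilon^{-1/2}$ is small, this gives $|\zeta|\lesssim s^{n-1}$, and so $\int|\zeta|\,dw\lesssim V_0^{1/2}$ across the layer. By (3), $\phi$ changes across the layer by $O(\sqrt{V_0/\epsilon})$, and $\sqrt r\,\phi_U$ changes by $O(\sqrt{V_0}/\epsilon)$. The explicit functions $\phi_n$ and $\sqrt\rho\,\partial_U\phi_n$ obey the same bounds.

Therefore, on the whole set $\epsilon/4\le U\le\epsilon$, $0\le V\le U$, the oscillation of $\chi$ and the square root of its flux are $O(\epsilon^\delta)$. These sets overlap when $\epsilon$ runs through powers of $1/2$. Summing over them produces the constant $\phi_0$ and bounds the first and last terms of (9). The second term is bounded by (18).

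For the third term, (5) and (8) give

$$2\omega=\ln r_U+\int_V^U\frac{r\phi_U^2}{r_U}\,dU,\qquad 2\omega_n=\int_V^U\rho\,(\partial_U\phi_n)^2dU .$$

On each dyadic interval the second integral is bounded, and so the two integrals differ by $O(\epsilon^\delta)$. Summing completes the proof of Theorem 1. ∎

## VI. Solutions on the threshold

To prove Theorem 2 we prescribe $D$ and solve for the data. By scaling lengths we may take $\mu$ as small as we like. In this section $w_*$ is not normalized to zero. There are two cases.

- Case A: $f(w)=w^{n-1}$ and $w_1=0$.
- Case B: $f(w)=e^{1/w}$ for $w<0$, $f(w)=0$ for $w\ge0$, and $w_1=1$.

On the initial ray, for $w\le w_1+\frac12$, take

$$\phi_w=f+P,\qquad r_{ww}=-r\phi_w^2,\qquad r(0)=1,\qquad r_w(0)=\ell .\tag{23}$$

When $P=0$ and $\ell=0$, concavity shows that $r$ has a simple zero at some $w<0$. This zero is the vertex of the initial cone. Choose $R>2$ larger than its distance from $w=0$.

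Let $\mathcal K$ be the set of pairs $(\ell,P)$ in which $0\le\ell\le\ell_0$ and $P$ is holomorphic in $|w|<R$, real for real $w$, and bounded by $\ell_0$. This set is convex, and it is compact for locally uniform convergence. For small $\ell_0$, every pair gives smooth data with a vertex in $(-R,0)$.

On the initial ray $g=2\lambda$ at the vertex and $(\ln g)_w=-\mu gr$. So $g$ and $r$ are bounded for $w\le\min(w_*,w_1)$, uniformly in $\mathcal K$ and $\mu$. We put $w_*=\infty$ if no singularity occurs.

We first record how $w_*$ depends on the data. It is lower semicontinuous, by continuous dependence on compact sets. If the data are analytic near $w_*$, then it is also upper semicontinuous. Indeed, Theorem 1 gives trapped circles at values of $w$ just above $w_*$. They persist for nearby data, and by (5) a ray containing one cannot reach a regular axis.

It follows that $w'=\min(w_*,0)$ is continuous on $\mathcal K$. Let $\lambda_0$ be the limit of $\lambda$ as $r\to0$ along the ray $w'$. It is continuous too, since $\lambda=\lambda_0+O(\mu r^2)$ uniformly. Define

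$$H=w'+\lambda_0 .$$

By (5) and (7), $H$ has the same sign as $w_*$, and it vanishes exactly when $w_*=0$.

If $\ell=0$, then $H<0$, because $w_*\ge0$ would force $\lambda>0$ at $w=0$ on the initial ray. If $\ell=\ell_0$, then $\lambda\ge\ell_0$ on the initial ray for $w\le0$. For small $\mu$, (5) and (7) then give $H\ge\ell_0/2$.

Now let $w''=\min(w_*,w_1)$. Apply Lemma 1 to the data on the ray $w''$, after rescaling as in section II. Undo the rescaling, and let $P^*(w)$ be the resulting function $\phi^*_w$ on the initial ray. For small $\mu$ it is holomorphic in $|w|<R$ and bounded by $C\mu\le\ell_0$. By Lemma 1, it depends continuously on $(\ell,P)$ wherever $w''$ does. This is true on all of $\mathcal K$ in case A, and on the set $H>0$ in case B.

In case A put $\varepsilon=0$ and $k\equiv1$. In case B take $0<\varepsilon<\ell_0/2$ and a continuous function $k$ with values in $[0,1]$, equal to 0 for $H\le\varepsilon/2$ and to 1 for $H\ge\varepsilon$. Consider the map

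$$(\ell,P)\mapsto\big(\Pi(\ell-H+\varepsilon),\ k(H)P^*\big),\tag{24}$$

where $\Pi$ is the nearest point projection onto $[0,\ell_0]$. It is a continuous map of $\mathcal K$ into itself, so it has a fixed point by the Schauder–Tychonoff theorem. The bounds on $H$ at $\ell=0$ and $\ell=\ell_0$ exclude the endpoints. Hence at the fixed point

$$H=\varepsilon,\qquad P=P^* .$$

*Proof of (a).* In case A the fixed point has $w_*=0$ and $\phi_w-\phi_w^*=w^{n-1}$. The data are analytic, and the index is $n$.

*Proof of (b).* In the data just found, replace $f$ by zero for $w>0$. Then $\phi$ is $C^{n-1}$. The solution is unchanged for $w\le0$, and it is the starred solution for small $w\ge0$. The transverse derivatives up to order $n-1$ match on the cone, since they obey the same transport equations in $x$ with the same initial values. The starred solution exists for all $x>0$ on a common interval of $w$ and has $\lambda^*>0$. So the singularity is locally naked. The second statement of (b) was proved in section IV.

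*Proof of (c).* In case B the fixed point has $w_*>0$. If $w_*\le1$, then $D$ would vanish identically on $(0,w_*]$, which we have shown to be impossible. So these solutions are regular for $w\le1$, and in particular they have no trapped circles there.

Let $\varepsilon\to0$ along a sequence for which the fixed points converge in $\mathcal K$. The data converge in $C^\infty$. The limit has $H=0$, so it has a first singularity at $w=0$. Let $\phi^*$ be its comparison solution.

Suppose that the analytic function $P-\phi_w^*$ is not identically zero. Since $f$ vanishes to infinite order at $w=0$, the function $D=f+P-\phi^*_w$ then vanishes to finite order. Section IV gives trapped circles near $\mathcal O$, and these would persist in the approximating solutions, which is a contradiction. Hence $P=\phi_w^*$. The limit solution is therefore the starred solution for $0\le w\le1$, and its singularity is locally naked.

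Finally, normalize this solution as in section II and add $s^{N-1}\psi(w/s)$ to $\phi_w$ on the initial ray. Here $\psi$ is a nonzero smooth function supported in $[\frac12,1]$. The region $w\le0$ and the starred solution are unchanged. Equation (12) gives

$$\lambda(y,s)=-s^{2N-1}\int\psi^2+O(s^{2N-2/3})<0$$

for small $s$. For each $N$, choose $s$ so small that this holds and that the added term is less than $1/N$ in $C^{N-2}$. These data form trapped circles and converge in $C^\infty$ as $N\to\infty$. ∎

## VII. Comparison with earlier results

Theorem 1 derives the self-similar form assumed in reference [2], with $\Lambda$ retained. It also shows that $n$ must be an integer. The reason is that $n-1$ is the order of a zero of the smooth function $D$. No condition has to be imposed on the extension of the limiting solution (8).

Reference [8] excludes naked singularities for generic data. Theorem 1 excludes locally naked ones for all data that are analytic on an outgoing ray crossing the light cone. In particular, no analytic solution can keep the untrapped exterior proposed in reference [7] down to arbitrarily small scales.

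The solutions of reference [9] are regular in the coordinate $-\tau^{1/2n}$, so they have $\tau\asymp|w|^{2n}$. By Theorem 2(b) their data cannot be $C^n$. For $n=4$, the case that fits the simulations, their $C^3$ regularity is therefore the best possible integer order. A locally naked singularity with smooth data must belong to case (ii), and Theorem 2(c) shows that such singularities exist on the threshold. We reach that threshold by sequences of data converging in $C^\infty$, whereas reference [9] constructs one-parameter families that are continuous in $C^2$.

Some questions remain open. We have not found the limiting profile in case (ii), and (9) controls the field, the metric and the energy flux but not higher derivatives. Nor do our results explain why the tuning procedure of references [3,7] displays $n=4$, or determine the critical exponents measured there.

## References

[1] M. W. Choptuik, Phys. Rev. Lett. **70**, 9 (1993).

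[2] D. Garfinkle, Phys. Rev. D **63**, 044007 (2001), gr-qc/0008023.

[3] F. Pretorius and M. W. Choptuik, Phys. Rev. D **62**, 124012 (2000).

[4] D. Garfinkle and C. Gundlach, "Perturbations of an exact solution for 2+1 dimensional critical collapse," gr-qc/0205107.

[5] G. Clément and A. Fabbri, "Critical collapse in 2+1 dimensional AdS spacetime: quasi-CSS solutions and linear perturbations," gr-qc/0109002.

[6] M. Cavaglià, G. Clément and A. Fabbri, "Approximately self-similar critical collapse in 2+1 dimensions," gr-qc/0404033.

[7] J. Jałmużna, C. Gundlach and T. Chmaj, "Scalar field critical collapse in 2+1 dimensions," arXiv:1510.02592.

[8] S. Cicortas, "Weak cosmic censorship for the circularly symmetric Einstein-scalar field system in 2+1 dimensions," arXiv:2605.19143.

[9] S. Cicortas and I. Rodnianski, "On critical collapse in the (2+1)-dimensional Einstein-scalar field system," arXiv:2612.15843.
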